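\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\iprod}[2]{\langle #1,#2\rangle}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\gain}{\operatorname{gain}}
\newcommand{\OPT}{\mathrm{OPT}}

\begin{document}

\title{On Agnostic Learning of Halfspaces:\\ Isotropic Decompositions and a Subexponential Algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that halfspaces over $\{0,1\}^n$ can be learned agnostically, under an arbitrary distribution and to excess error $\eps$, in time $\exp(\tilde O(n^{6/7}/\eps^3))$. Nothing is assumed about the weights, the margin or the noise. To our knowledge, no algorithm with running time $2^{o(n)}$ was known, even for constant $\eps$. The result extends to integer inputs of moderate bit length, and to arbitrary Boolean functions of several halfspaces.

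Our main tool is a log-determinant potential, similar to the function that underlies radial isotropic position. We cut the sample until each piece is isotropic and all quadratic forms have small variance on it. Every cut lowers the determinant, and integrality keeps the determinant from falling far.

We then prove a dichotomy for such a piece. Either the target halfspace is close on it to a polynomial of low degree, or its normal can be recovered, with probability far above $2^{-n}$, from a single random Gaussian vector.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $\Omega=\{-B,\ldots,B\}^n$, where $B\ge1$ is an integer. The case $B=1$ contains the Boolean cube. A \emph{halfspace} over $\Omega$ is a function
\[
f(x)=\sign(\iprod{w}{x}-\theta)\in\{-1,1\},\qquad w\in\RR^n,\quad\theta\in\RR .
\]
As $\Omega$ is finite, we may assume that none of its points lies on the bounding hyperplane. Disjunctions and majorities are simple examples. Decision lists are a more instructive one: their weights may have to decrease geometrically, so that different inputs are decided at very different scales.

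\begin{definition}\label{def:agn}
{\bf Agnostic learning \cite{KSS}.} Let $\mathcal C$ be a class of functions from $\Omega$ to $\{-1,1\}$. For a distribution $\mathcal D$ on $\Omega\times\{-1,1\}$, put
\[
\err(h)=\Pr_{(x,y)\sim\mathcal D}[h(x)\ne y],\qquad \OPT=\min_{f\in\mathcal C}\err(f).
\]
An algorithm \emph{learns $\mathcal C$ agnostically in time $T$} if, for every $\mathcal D$, it uses independent examples from $\mathcal D$ to produce, in time $T$, a function $h$ that can be evaluated in time $T$ and satisfies $\err(h)\le\OPT+\eps$ with probability at least $9/10$.
\end{definition}

A sample of size $O(n/\eps^2)$ suffices for halfspaces, and trying all the dichotomies that halfspaces induce on it takes time $(1/\eps)^{O(n)}$. The problem addressed here is whether an exponent linear in $n$ is necessary, say for constant $\eps$ on the cube.

\paragraph{Polynomial regression.}
Kalai et al.~\cite{KKMS} showed that a class can be learned agnostically whenever its members are close in $L_1$ to a known linear space of small dimension. With the space of low-degree polynomials, this handles halfspaces under special distributions, such as the uniform one, and disjunctions under all distributions in time $2^{\tilde O(\sqrt n)}$. A kernel method handles halfspaces with margin $\gamma$ in time $2^{\tilde O(1/\gamma)}$~\cite{SSS}.

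For general halfspaces no fixed space will do. Approximating all majority functions pointwise requires dimension $2^{\Omega(n)}$~\cite{Raz,KS}, and this bound extends to correlational statistical query algorithms~\cite{GKK}. The space must therefore depend on the distribution of the inputs. Diakonikolas, Kane and Ren~\cite{DKR} used such a dependence to reduce the time for disjunctions to $2^{\tilde O(n^{1/3})}$.

\paragraph{Hardness.}
The problem is NP-hard when $h$ is required to be a halfspace~\cite{GR}. For unrestricted $h$, polynomial time is ruled out under average-case or lattice assumptions~\cite{Dan,Tie}. These results leave room for a subexponential algorithm.

\paragraph{Radial isotropic position.}
Artstein-Avidan, Kaplan and Sharir~\cite{AKS} compute the radial isotropic position of Barthe~\cite{Bar} and Forster~\cite{For} through the function
\[
\Phi(t)=\log\det\Bigl(\sum_i e^{t_i}x_ix_i^T\Bigr).
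\]
If $u_i$ are the weighted points after they are made isotropic, the Hessian of $\Phi$ is the Laplacian of the graph with edge weights $\iprod{u_i}{u_j}^2$. They show that a small nontrivial eigenvalue of this Laplacian splits the points into two nearly orthogonal groups, and they exclude such splits by an assumption on the input. Our condition on quadratic forms can be read as a large gap for this Hessian (see the remark in Section~\ref{sec:cells}). We enforce it by splits, and pay for them with the resulting decrease of a log-determinant.

\paragraph{Our results.}
All logarithms are natural, $0<\eps<1/2$, and $\ell=\log(2nB/\eps)$.

\begin{thm}\label{thm:learn}
Halfspaces over $\Omega$ can be learned agnostically in time $\exp\bigl(O(n^{6/7}\eps^{-3}\ell^7)\bigr)$. More generally, the class of all Boolean functions of $k$ halfspaces can be learned agnostically in time
\[
\exp\bigl(O(k^4n^{6/7}\eps^{-3}(\ell+\log k)^7)\bigr).
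\]
\end{thm}

For constant $\eps$ and $k$ the time is $2^{o(n)}$ whenever $\log B\le n^{1/50}$. The theorem follows from a statement that involves no labels.

\begin{thm}\label{thm:feat}
There is a randomized algorithm that receives points $x_1,\ldots,x_N\in\Omega$, with repetitions allowed, and outputs at most
\[
D=\exp\bigl(O(n^{6/7}\eps^{-3}\ell^7)\bigr)
\]
integer vectors in $\RR^N$, in time $(ND)^{O(1)}$, with the following property. Let $\mathcal P$ be the intersection of their span with $[-1,1]^N$. Then every halfspace $f$ satisfies
\[
\EE\,\min_{P\in\mathcal P}\frac1N\sum_{i=1}^N|P_i-f(x_i)|\le7\eps .
\]
\end{thm}

We call the output vectors \emph{features}. Running times are in the real-number model, in which we allow elementary functions, symmetric eigendecompositions and Gaussian sampling. We do not carry out a finite-precision analysis.

\paragraph{The first technique, using the determinant.}
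In Section~\ref{sec:cells} we cut the points into isotropic \emph{cells} on which all quadratic forms have small variance and inner products between points have light tails. A cut is made only when it lowers a log-determinant potential by $\Lambda=\eps^2n^{1/7}$ times the entropy that it creates. For integer points the potential varies in a range of length $O(n\ell)$. The total entropy is therefore $O(n\ell/\Lambda)$, however often the procedure is restarted on subsets.

\paragraph{The second technique, using the Fourier transform.}
If few points of a cell are near the target hyperplane, a polynomial of low degree approximates $f$ there. Otherwise the cell has a large Fourier coefficient in the normal direction. We show in Section~\ref{sec:fourier} that this direction can then be guessed at a cost of about $n^{2/3}\Lambda^{1/3}$ bits. A correct guess classifies about a $1/\Lambda$ fraction of the cell, and we recurse on the rest. Balancing $n/\Lambda$ against $\Lambda\cdot n^{2/3}\Lambda^{1/3}$ gives the exponent $6/7$.

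\paragraph{Other algorithmic approaches.}
The closest earlier works are \cite{DKR} and the algorithm of Alman, Patel and Servedio~\cite{APS}, which learns functions of a constant number of halfspaces in time $2^{\tilde O(\sqrt n)}$ when the labels are free of noise. The latter combines Forster's transform with the guessing of a Gaussian vector that is slightly correlated with a normal, and we borrow the idea of such a guess. Forster's transform was used earlier for bounded random noise~\cite{DKT}. These methods make progress on the points of large margin. In the agnostic setting the labels may be uninformative on precisely those points, so we have to account for almost all of the sample.

Several other ingredients have precedents. Removing outliers from integer data, with a volume as the potential, is due to Blum et al.~\cite{BFKV} and to Dunagan and Vempala~\cite{DV}. The test for a quadratic form of large variance appears in robust estimation~\cite{DKK}. Decompositions that trade entropy for control of the covariance were studied by Eldan~\cite{Eld}. Our estimator of the normal is a step of Hyv\"arinen's fixed-point iteration~\cite{Hyv}, with a correction for Gaussian noise.

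\paragraph{Summary of the contribution.}\mbox{}

\smallskip\noindent{\bf (1)} We give a subexponential agnostic learner for halfspaces over the cube, for all distributions and all weights.

\smallskip\noindent{\bf (2)} We show that integer point sets decompose, with sublinear entropy, into isotropic pieces with strong moment bounds, and that a single budget covers all the stages of a recursion.

\smallskip\noindent{\bf (3)} We show that the large Fourier coefficients of such a piece can be located by random guessing.

\section{Cutting a set into isotropic cells: Definitions and properties}\label{sec:cells}

This section states what we need about the decomposition. The proofs are in Appendix~\ref{app:cells}.

We append the coordinate $1$ to every point, and keep writing $n$ for the dimension. The points are now nonzero, and halfspaces have the form $\sign\iprod wx$. Put
\begin{equation}\label{eq:par}
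L=20n\ell/\eps,\qquad \Lambda=\eps^2n^{1/7},\qquad \Gamma=50\Lambda\log^2L .
\end{equation}
We assume that $\eps\ge n^{-1/14}$ and that $n$ exceeds a suitable absolute constant; Section~\ref{sec:exh} deals with the other cases. Then $1\le\Lambda\le\Gamma\le L$ and $L\ge100$.

\begin{definition}\label{def:cell}
A \emph{cell} is a nonempty sub-multiset $S$ of the input, together with a Euclidean norm $|\cdot|$ on its span $V$, such that $|x|^2\le2L$ for all $x\in S$. Let $d=\dim V$, and let $\Delta$ be the Gram determinant, in this norm, of a basis of the lattice $\ZZ^n\cap V$. The \emph{potential} of the cell is
\[
\Psi(S)=|S|\,\psi(S)+\sum_{x\in S}|x|^2,\qquad\text{where}\qquad\psi(S)=d\log(6L)-\log\Delta .
\]
\end{definition}

When working in a cell we use coordinates that are orthonormal for its norm. We write $\EE_S$ and $\Pr_S$ for a uniformly random $x\in S$, and put $\Sigma_S=\EE_S\,xx^T$. The cell is \emph{isotropic} if $\Sigma_S=I$. A nonempty subset of a cell is regarded as a cell, with the restricted norm. The \emph{initial cell} is the entire input, with the standard norm divided by $B\sqrt n$.

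\begin{lem}\label{lem:pot}
Every cell has $\psi(S)\ge0$. If $S'\subseteq S$ spans a space of dimension $d'$, then $\psi(S')\le\psi(S)-(d-d')$. The initial cell has potential at most $\eps LN$.
\end{lem}

In particular, deleting points or partitioning a cell never increases the total potential. To measure the decrease we use the nonnegative function
\[
\gamma(\sigma)=\begin{cases}\sigma-1-\log\sigma&\text{for }\sigma\ge1/2,\\ \log2-\sigma&\text{for }0\le\sigma\le1/2.\end{cases}
\]
Let $A$ be a nonempty subset of an isotropic cell $S$. Put $\gain(A)=\sum_{i=1}^d\gamma(\sigma_i)$, where $\sigma_1,\ldots,\sigma_d$ are the eigenvalues of $\Sigma_A$ as an operator on $V$, zeros included. Call $A$ \emph{profitable} if
\[
\gain(A)\ge\Lambda\log(e|S|/|A|).
\]

We test only a short list of subsets. Let $M_0$ maximize the variance of $x^TMx$ over $S$, among symmetric matrices $M$ with Frobenius norm $\|M\|_F=1$. Finding it is an eigenvector computation. The \emph{candidates} are the nonempty sets of the forms
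\[
\{x\in S:\ \pm(x^TM_0x-\tr M_0)\ge y\}\qquad\text{and}\qquad\{x\in S:\ |\iprod{x}{x_0}|\ge y\},
\]
where $y>0$ and $x_0\in S$. There are $O(|S|^2)$ of them.

\medskip\noindent{\bf The refinement procedure.}
To \emph{refine} a cell, apply to it the first applicable operation below, and continue in the same way with the resulting cells until no operation applies.

\smallskip\noindent{\bf (i) Trim.} If some point has $|x|^2>L$, delete it.

\smallskip\noindent{\bf (ii) Rescale.} If $\Sigma_S\ne I$, pass to an orthonormal eigenbasis of $\Sigma_S$, with eigenvalues $\sigma_i$, and replace the squared norm by $\sum_ix_i^2/\max(\sigma_i,1/2)$.

\smallskip\noindent{\bf (iii) Split.} If some candidate $A$ is profitable, replace $S$ by $A$ and $S\setminus A$, and rescale $A$.

\begin{lem}\label{lem:ops}
These operations produce valid cells and do not increase the total potential. A trim lowers it by at least $L$, and a split lowers it by at least $\Lambda|A|\log(e|S|/|A|)$. A cell of potential at most $\eps LN$ is refined in time $(NL)^{O(1)}$.
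\end{lem}

\begin{definition}\label{def:reg}
A cell $S$ is \emph{regular} if it is isotropic and has the following properties.

\smallskip\noindent{\rm (a)} $|x|^2\le L$ for all $x\in S$.

\smallskip\noindent{\rm (b)} $\EE_S(x^TMx-\tr M)^2\le\Gamma\|M\|_F^2$ for every symmetric matrix $M$.

\smallskip\noindent{\rm (c)} $\Pr_S[\,|\iprod x{x_0}|\ge y\,]\le\exp(1-y^2/(8L\Lambda))$ for all $x_0\in S$ and $y>0$.
\end{definition}

\begin{lem}\label{lem:reg}
All the cells that are output by the refinement procedure are regular.
\end{lem}

By duality and the Cauchy--Schwarz inequality, (b) implies that every function $h$ on $S$ satisfies
\begin{equation}\label{eq:dual}
\bigl\|\EE_S[(xx^T-I)h(x)]\bigr\|_F^2\le\Gamma\,\EE_Sh^2 .
\end{equation}

\noindent{\bf Remark.} Suppose that $d\gg\Gamma$. Taking $M=I$ in (b) shows that most points have $|x|^2=(1+o(1))d$, so the cell is close to radial isotropic position. With $u_i=x_i/\sqrt{|S|}$, and for $h$ of mean zero, the left side of \eqref{eq:dual} equals $\sum_{i,j}\iprod{u_i}{u_j}^2h(x_i)h(x_j)$. It is thus small in comparison with $d\,\EE_Sh^2$. This is the sense in which the Hessian of $\Phi$ has a large gap on a regular cell.

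\section{Isotropy and the Fourier transform}\label{sec:fourier}

Throughout this section $S$ is a regular cell. On $S$, a halfspace has the form $f(x)=\sign\iprod wx$ for a vector $w\in V$ that has unit length in the norm of the cell. Put
\begin{equation}\label{eq:par2}
\lambda=200\,\eps^{-5/2}\sqrt{\log L},\qquad s=(L^2\Gamma)^{-1/3},\qquad K=\lambda^2/s,\qquad J=\lceil\lambda+L\rceil .
\end{equation}
We say that $f$ is \emph{spread} on $S$ if $\Pr_S[\,|\iprod wx|\le1/\lambda\,]\le\eps$.

\begin{lem}\label{lem:poly}
If $f$ is spread on $S$, there is a polynomial $p$ of degree at most $m=\lceil6\lambda\sqrt L/\eps\rceil$ such that $|p|\le1$ on $S$ and $\EE_S|p-f|\le3\eps$.
\end{lem}

\noindent{\bf Proof.}
Jackson's theorem~\cite{Riv} states that a $\kappa$-Lipschitz function on $[-a,a]$ is uniformly within $6\kappa a/m$ of a polynomial of degree $m$. Apply it to $\phi(t)=\max(-1,\min(1,\lambda t))$ on $[-\sqrt L,\sqrt L]$, and divide the resulting polynomial by $1+\eps$. We get a polynomial that is bounded by $1$ and is within $2\eps$ of $\phi$ on this interval. Substitute $t=\iprod wx$, which lies in the interval by (a). Finally, $\phi(t)$ differs from $\sign t$ only when $|t|<1/\lambda$, and then by at most $1$. $\Box$

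\begin{lem}\label{lem:freq}
If $f$ is not spread on $S$, there is a number $a\in[\eps\lambda/5,\lambda]$ with $\EE_S\cos(a\iprod wx)\ge\eps/2$.
\end{lem}

\noindent{\bf Proof.}
Draw $a$ from the density $\frac2\lambda(1-a/\lambda)$ on $[0,\lambda]$. For every real $t$,
\[
\EE_a\cos(at)=\Bigl(\frac{\sin(\lambda t/2)}{\lambda t/2}\Bigr)^2 .
\]
This is nonnegative, and it is at least $0.9$ for $|t|\le1/\lambda$. Hence $\EE_a\EE_S\cos(a\iprod wx)>0.9\eps$. The values $a<\eps\lambda/5$ have probability at most $0.4\eps$, and the claim follows. $\Box$

\medskip
The next lemma is the core of the argument. For $g\in V$ define
\[
F(g)=\EE_S\bigl[x\,\sin\iprod xg\;e^{s|x|^2/2}\bigr].
\]
We will evaluate $F$ at a noisy copy $g$ of a frequency $v$. The noise is typically much longer than $v$. Nevertheless, its effect on $F$ is almost exactly a known multiple of the noise itself, which can be cancelled.

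\begin{lem}\label{lem:est}
Let $v\in V$ and $\beta=\EE_S\cos\iprod xv$. If $g=v+\xi$ with $\xi\sim N(0,sI)$, then
\[
\EE_\xi\,|\beta g-F(g)-\beta v|^2\le5 .
\]
\end{lem}

\noindent{\bf Proof.}
Let $He_k$ be the monic Hermite polynomials for the standard Gaussian measure, and put
\[
W_k(x)=(\sqrt s\,|x|)^k\,He_k\Bigl(\frac{\iprod x\xi}{\sqrt s\,|x|}\Bigr).
\]
We use their generating function and their orthogonality relations (see \cite{Jan}), in the form
\[
e^{i\iprod x\xi+s|x|^2/2}=\sum_{k\ge0}\frac{i^k}{k!}W_k(x),\qquad
\EE_\xi\,W_k(x)W_j(x')=\delta_{kj}\,k!\,s^k\iprod x{x'}^k .
\]
Let $h_k(x)$ be the $k$-th derivative of the sine function at $\iprod xv$, so that $|h_k|\le1$. Multiplying the first identity by $e^{i\iprod xv}$ and taking imaginary parts gives
\[
F(g)=\sum_{k\ge0}F_k,\qquad F_k=\frac1{k!}\EE_S[x\,h_k(x)W_k(x)] .
\]
The terms are orthogonal in $L_2(\xi)$. For independent random $x,x'\in S$ we have
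\begin{equation}\label{eq:chaos}
\EE_\xi|F_k|^2=\frac{s^k}{k!}\,\EE_{x,x'}\bigl[\iprod x{x'}^{k+1}h_k(x)h_k(x')\bigr].
\end{equation}
Since $\beta g-\beta v=\beta\xi$ is linear in $\xi$, the quantity to be bounded equals
\[
|F_0|^2+\EE_\xi|F_1-\beta\xi|^2+\EE_\xi|F_2|^2+\sum_{k\ge3}\EE_\xi|F_k|^2 .
\]
We treat the four parts in turn. Note that $d=\EE_S|x|^2\le L$. Also, $\Gamma\le L$ implies $s\Gamma\le1$ and $s^2L\Gamma\le1$.

\smallskip\noindent\emph{Degree zero.} The coordinates of $x$ are orthonormal functions on $S$. By Bessel's inequality, $|F_0|^2=|\EE_S[xh_0]|^2\le1$.

\smallskip\noindent\emph{Degree one.} We have $\EE_Sh_1=\beta$, so $F_1-\beta\xi=\EE_S[(xx^T-I)h_1]\,\xi$. By \eqref{eq:dual}, its expected squared norm is at most $s\Gamma\le1$.

\smallskip\noindent\emph{Degree two.} By \eqref{eq:dual}, every function $h$ satisfies
\[
\|\EE_S[xx^Th]\|_F^2\le2\Gamma\,\EE_Sh^2+2d\,(\EE_Sh)^2 .
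\]
Apply this to $h=x_jh_2$, for each coordinate $x_j$, and sum over $j$. By \eqref{eq:chaos} and Bessel's inequality,
\[
\EE_\xi|F_2|^2=\frac{s^2}2\sum_{j=1}^d\|\EE_S[xx^Tx_jh_2]\|_F^2\le s^2d(\Gamma+1)\le2 .
\]

\smallskip\noindent\emph{Higher degrees.} Put $Y=|\iprod x{x'}|$. Then $Y\le L$ by (a), and $\EE Y^2=d$ by isotropy. By \eqref{eq:chaos},
\[
\sum_{k\ge3}\EE_\xi|F_k|^2\le\frac{s^3}6\,\EE[Y^4e^{sY}].
\]
The event $Y^2\le L\Gamma$ contributes at most $eL\Gamma d\le eL^2\Gamma$ to the last expectation. For an integer $j\ge1$, the event $jL\Gamma<Y^2\le(j+1)L\Gamma$ has probability at most $\exp(1-6j\log^2L)$ by (c), and on it $Y^4e^{sY}\le L^4e^{j+1}$. These events together contribute at most $1$. Hence $\EE[Y^4e^{sY}]\le4L^2\Gamma=4s^{-3}$, and the higher degrees contribute less than $1$. $\Box$

\medskip
A \emph{trial} in $S$ consists of drawing $g\sim N(0,sI)$ and listing the unit vectors in the directions of the nonzero vectors among
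\[
(j/J)\,g-F(g),\qquad j=1,\ldots,J .
\]
A trial does not depend on $f$. Call a unit vector $u$ \emph{accurate} if $|u-w|^2\le\eps/(4\log L)$.

\begin{prop}\label{prop:guess}
If $f$ is not spread on $S$, a trial lists an accurate vector with probability at least $e^{-K}/4$.
\end{prop}

\noindent{\bf Proof.}
Take $v=aw$, with $a$ as in Lemma~\ref{lem:freq}, and define $\beta\ge\eps/2$ as in Lemma~\ref{lem:est}. Choose $j$ with $|j/J-\beta|\le1/J$. Put $z(g)=(j/J)g-F(g)$, and let $\mathcal G=\{g:|z(g)-\beta v|\le5\}$.

Suppose first that $g\sim N(v,sI)$. Then $\EE|g|^2\le\lambda^2+L\le J^2$, so Lemma~\ref{lem:est} gives
\[
\EE|z(g)-\beta v|^2\le(\sqrt5+1)^2<11 .
\]
Thus $\mathcal G$ has probability at least $1/2$. The density of $N(v,sI)$ with respect to $N(0,sI)$ has second moment $e^{|v|^2/s}\le e^K$ under the latter measure. By the Cauchy--Schwarz inequality, $\mathcal G$ has probability at least $e^{-K}/4$ under $N(0,sI)$.

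Finally, $|\beta v|\ge\eps^2\lambda/10>5$. So for $g\in\mathcal G$ we have $z(g)\neq0$ and
\[
\Bigl|\frac{z(g)}{|z(g)|}-w\Bigr|\le\frac{2\cdot5}{|\beta v|}\le\frac{100}{\eps^2\lambda}=\sqrt{\frac{\eps}{4\log L}} .\qquad\Box
\]

\medskip
For a unit vector $u$, choose $\theta\in(0,2\sqrt{\Gamma+1}\,]$ so as to maximize $\theta^2\Pr_S[\,|\iprod ux|\ge\theta\,]$. The \emph{outer part} of $S$ with respect to $u$ is $S_u=\{x\in S:|\iprod ux|\ge\theta\}$.

\begin{lem}\label{lem:outer}
We have $|S_u|\ge|S|/(32\Gamma\log L)$. If $u$ is accurate, then $\sign\iprod ux\ne f(x)$ for at most $\eps|S_u|$ points of $S_u$.
\end{lem}

\noindent{\bf Proof.}
Put $t=\iprod ux$ and $\Theta=2\sqrt{\Gamma+1}$. Then $\EE_St^2=1$, and (b) with $M=uu^T$ gives $\EE_St^4\le\Gamma+1$. In the identity
\[
1=\int_0^\infty2y\Pr\nolimits_S[\,|t|\ge y\,]\,dy,
\]
each of the ranges $y\le1/2$ and $y\ge\Theta$ contributes at most $1/4$. The range between them therefore contributes at least $1/2$, whence
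\begin{equation}\label{eq:theta}
\theta^2\,\frac{|S_u|}{|S|}\ge\frac1{4\log(2\Theta)}\ge\frac1{4\log L}.
\end{equation}
The first claim follows, because $\theta^2\le8\Gamma$. A point of $S_u$ with the wrong sign satisfies $|\iprod{u-w}x|\ge\theta$. By isotropy there are at most $|S|\,|u-w|^2/\theta^2$ such points. For accurate $u$ this is at most $\eps|S_u|$, by \eqref{eq:theta}. $\Box$

\section{Computing the features}\label{sec:alg}

This section proves Theorem~\ref{thm:feat}. The passage to Theorem~\ref{thm:learn} is routine, and is given in Appendix~\ref{app:learn}.

\subsection{An exhaustive solution}\label{sec:exh}

The indicator vectors of the distinct input points represent every function exactly, and their number is $\exp(O(n\ell))$. This is within the bound of Theorem~\ref{thm:feat} if $n$ is bounded. The same holds if $\eps<n^{-1/14}$, since then $n^{6/7}\eps^{-3}\ge n$. We may therefore keep the assumptions of Section~\ref{sec:cells}.

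\subsection{The recursive solution: An overview}

Put
\[
R=\lceil32\,\Gamma\log L\,\log(1/\eps)\rceil,\qquad H=2L/\Lambda,\qquad T=\lceil4e^K\log(R/\eps)\rceil .
\]
The algorithm has $R$ levels, and starts at level $1$ with the initial cell. To process a cell, it refines it, and \emph{drops} each resulting regular cell that has fewer than $Ne^{-H}$ points. In each remaining regular cell $S$ it does the following.

\smallskip\noindent{\bf (1)} For every monomial of degree at most $m$ in the original coordinates, it outputs the vector that equals this monomial on $S$ and vanishes elsewhere.

\smallskip\noindent{\bf (2)} It performs $T$ independent trials in $S$. For every listed $u$, it outputs the vector that equals $\sign\iprod ux$ on $S_u$ and vanishes elsewhere.

\smallskip\noindent{\bf (3)} Unless the last level has been reached, it processes the cell $S\setminus S_u$ at the next level, for every listed $u$ for which this set is nonempty.

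\subsection{Bounding the number of features}

A trial lists at most $J$ vectors, and refinement produces disjoint cells. Hence the sizes of the regular cells at level $j$ sum to at most $N(TJ)^{j-1}$. At most $e^H(TJ)^{j-1}$ of these cells are kept, and each of them outputs at most $(n+1)^m+TJ$ features. The logarithm of the number of features is therefore $O(H+R\log(TJ)+m\log n)$.

We have $\log L=O(\ell)$ and $\log(TJ)=O(K+\ell)$. Substituting \eqref{eq:par} and \eqref{eq:par2} gives
\begin{align*}
H&=O(n^{6/7}\eps^{-3}\ell),\\
R\log(TJ)&=O(\Lambda\ell^4)\cdot O\bigl(\eps^{-5}(n/\eps)^{2/3}\Lambda^{1/3}\ell^{7/3}\bigr)=O(n^{6/7}\eps^{-3}\ell^7),\\
m\log n&=O(n^{1/2}\eps^{-4}\ell^2)=O(n^{4/7}\eps^{-3}\ell^2).
\end{align*}
The last step uses $\eps\ge n^{-1/14}$. This is the asserted bound on $D$. No cell has a larger potential than the initial one, so the bound on the running time follows from Lemma~\ref{lem:ops}.

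\subsection{Bounding the error}

Fix a halfspace $f$. We follow a part of the recursion, consisting of disjoint cells at each level, and construct an approximation $P$ of $f$ along the way. We start with the initial cell. Whenever we reach a regular cell $S$ that is not dropped, there are three cases.

\smallskip\noindent{\bf (i)} If $f$ is spread on $S$, we let $P$ equal the polynomial of Lemma~\ref{lem:poly} on $S$, and stop following $S$.

\smallskip\noindent{\bf (ii)} Otherwise, if some listed vector is accurate, we take the first such $u$. We let $P=\sign\iprod ux$ on $S_u$, and follow $S\setminus S_u$.

\smallskip\noindent{\bf (iii)} Otherwise we say that $S$ \emph{fails}, and stop following it.

\smallskip
On all the points that receive no value in this way we put $P=0$. The sets on which values are assigned are disjoint, so $P\in\mathcal P$. By Lemmas~\ref{lem:poly} and~\ref{lem:outer}, these sets contribute at most $3\eps N$ to $\sum_i|P_i-f(x_i)|$. Every other point contributes $1$, and belongs to one of four kinds.

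\medskip\noindent{\bf Trimmed points.}
Consider the total potential of the cells that are currently being followed. By Lemmas~\ref{lem:pot} and~\ref{lem:ops}, it starts at no more than $\eps LN$, stays nonnegative, and never increases, also when we pass from one level to the next. Each trim lowers it by at least $L$. So at most $\eps N$ points are trimmed.

\medskip\noindent{\bf Points in dropped cells.}
Let $N_i$ be the size of the followed cell that contains the $i$-th point, or of the last one that did, and put
\[
\mathcal H=\sum_{i=1}^N\log(N/N_i).
\]
Initially $\mathcal H=0$. A split with $p=|A|/|S|$ increases $\mathcal H$ by
\[
|S|\Bigl(p\log\frac1p+(1-p)\log\frac1{1-p}\Bigr)\le|A|\log(e/p).
\]
By Lemma~\ref{lem:ops}, this is at most $1/\Lambda$ times the decrease of the potential. So all the splits, at all levels, contribute at most $\eps LN/\Lambda$.

Removing $q$ points from a cell of size $r>q$, by a trim or as an outer part, increases $\mathcal H$ by $(r-q)\log\frac r{r-q}\le q$. These removals contribute at most $N$ in total. Thus, at the end,
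\[
\mathcal H\le\eps LN/\Lambda+N\le\eps HN .
\]
Every point of a dropped cell has $\log(N/N_i)>H$, so there are at most $\eps N$ such points.

\medskip\noindent{\bf Points in failed cells.}
The trials in a cell are independent of the random choices that led us to it. By Proposition~\ref{prop:guess}, the cell fails with conditional probability at most $(1-e^{-K}/4)^T\le\eps/R$. The followed cells at each level are disjoint, so the expected number of points in failed cells is at most $\eps N$.

\medskip\noindent{\bf Points that survive the last level.}
By Lemma~\ref{lem:outer}, each level removes at least a $1/(32\Gamma\log L)$ fraction of the points that are still being followed. By the choice of $R$, at most $\eps N$ points remain.

\medskip
Adding up, $\EE\sum_i|P_i-f(x_i)|\le7\eps N$. This completes the proof of Theorem~\ref{thm:feat}. $\Box$

\medskip\noindent{\bf Remark.}
The bound on the entries of the inputs serves to bound the range of the potential. Our argument does not cover real inputs of unbounded precision, and we leave that case open. We also see no reason to expect that the exponent $6/7$ is optimal.

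\appendix

\section{Cutting a set into isotropic cells: Proofs}\label{app:cells}

We will use the inequality
\begin{equation}\label{eq:gamma}
\gamma(\sigma)\ge\frac{(\sigma-1)^2}{2\max(1,\sigma)}\qquad\text{for all }\sigma\ge0 .
\end{equation}
For $\sigma\ge1/2$ it follows from $\gamma(\sigma)=\int_1^\sigma(t-1)\,dt/t$. On $[0,1/2]$ the left side is linear and the right side is convex, and the inequality holds at both endpoints.

\subsection{The potential}

\noindent{\bf Proof of Lemma~\ref{lem:pot}.}
Let $V'$ be the span of $S'$, and let $\Delta'$ be the corresponding Gram determinant. Extend a basis of $\ZZ^n\cap V'$ to a basis of the vector space $V$ by adding $d-d'$ points of $S$. The resulting vectors generate a full-rank sublattice of $\ZZ^n\cap V$, so their Gram determinant is at least $\Delta$. By Hadamard's inequality it is at most $\Delta'(2L)^{d-d'}$. Hence
\[
\psi(S)-\psi(S')\ge(d-d')\log3\ge d-d' .
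\]
The same argument with $V'=\{0\}$ gives $\psi(S)\ge0$.

In the standard norm, the Gram determinant of linearly independent integer vectors is a positive integer. So the initial cell has $\Delta\ge(B^2n)^{-d}$, and its points have norm at most $1$. Its potential is at most
\[
N\bigl(n\log(6LB^2n)+1\bigr)\le N\bigl(n(3\ell+5)+1\bigr)\le20n\ell N=\eps LN .\qquad\Box
\]

\subsection{The three operations}

\noindent{\bf Proof of Lemma~\ref{lem:ops}.}
A trim removes a term larger than $L$ from $\sum|x|^2$. By Lemma~\ref{lem:pot}, it does not increase $|S|\psi(S)$.

A rescaling is applied only when all squared norms are at most $L$, and it at most doubles them. So it produces a valid cell. Put $\sigma_i'=\max(\sigma_i,1/2)$. The rescaling divides $\Delta$ by $\prod_i\sigma_i'$, and changes $\EE_S|x|^2$ from $\sum_i\sigma_i$ to $\sum_i\sigma_i/\sigma_i'$. The potential therefore decreases by
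\begin{equation}\label{eq:drop}
|S|\sum_i\Bigl(\sigma_i-\frac{\sigma_i}{\sigma_i'}-\log\sigma_i'\Bigr)=|S|\sum_i\gamma(\sigma_i)\ge0 .
\end{equation}

Consider a split. Here $A\ne S$, because $\gain(S)=0$. Let $d'$ be the dimension of the span of $A$. By Lemma~\ref{lem:pot}, passing to $A$ and $S\setminus A$ lowers the potential by at least $|A|(d-d')\ge|A|(d-d')\gamma(0)$. This accounts for the zero eigenvalues of $\Sigma_A$. The rescaling of $A$ accounts for the other eigenvalues, by \eqref{eq:drop}. The total decrease is at least $|A|\gain(A)$, as required.

There are at most $N$ trims and at most $N$ splits. A rescaling with all $\sigma_i\ge1/2$ makes the cell isotropic, so it is followed by a trim, by a split, or by the output of the cell. Any other rescaling lowers the potential by at least $1/8$, by \eqref{eq:gamma} and \eqref{eq:drop}. Thus there are $O(NL)$ operations, and each takes time polynomial in $N$ and $n$. $\Box$

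\subsection{Regularity}

\noindent{\bf Proof of Lemma~\ref{lem:reg}.}
Let $S$ be a cell to which no operation applies. It is isotropic and satisfies (a). Moreover, every candidate $A$, with $p=|A|/|S|$, satisfies
\begin{equation}\label{eq:noprofit}
\gain(A)<\Lambda\log(e/p).
\end{equation}

We first prove (c). The bound is trivial for $y^2<2L$, so assume that $y^2\ge2L$. Let $A=\{x\in S:|\iprod x{x_0}|\ge y\}$, which we may assume to be nonempty. The largest eigenvalue $\sigma$ of $\Sigma_A$ is at least $y^2/|x_0|^2\ge y^2/L\ge2$. By \eqref{eq:gamma}, $\gain(A)\ge\sigma/8\ge y^2/(8L)$. Now (c) follows from \eqref{eq:noprofit}.

For (b) it suffices to consider $M_0$. Put $q(x)=x^TM_0x-\tr M_0$. This function has mean zero on $S$, and $|q|\le L+\sqrt d\le2L$. Let $1\le y\le2L$, and let $A$ be one of the sets $\{q\ge y\}$ and $\{q\le-y\}$, assumed nonempty. Then
\[
\|\Sigma_A-I\|_F\ge|\tr((\Sigma_A-I)M_0)|=|\EE_Aq|\ge y .
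\]
Since $p\Sigma_A\preceq\Sigma_S=I$, all the eigenvalues of $\Sigma_A$ are at most $1/p$. So \eqref{eq:gamma} gives $\gain(A)\ge py^2/2$, and by \eqref{eq:noprofit},
\[
py^2\le2\Lambda\log(e/p).
\]
Either $py^2\le1$, or $\log(e/p)\le\log(4eL^2)\le3\log L$. In both cases $py^2\le6\Lambda\log L$. Consequently,
\[
\EE_Sq^2\le1+\int_1^{2L}2y\cdot\frac{12\Lambda\log L}{y^2}\,dy=1+24\Lambda\log L\,\log(2L)\le\Gamma .\qquad\Box
\]

\section{Additional material for Section~\ref{sec:alg}: From features to a learner}\label{app:learn}

We prove Theorem~\ref{thm:learn} with excess error $O(\eps)$, which suffices after dividing $\eps$ by a constant. The argument adapts the regression method of \cite{KKMS} to features that are defined only on the sample.

\medskip\noindent{\bf Several halfspaces.}
We first extend Theorem~\ref{thm:feat} to functions $f=G(f_1,\ldots,f_k)$, where $G$ is Boolean and the $f_j$ are halfspaces. Run the algorithm with $\eps/k$ in place of $\eps$, and output all the coordinatewise products of at most $k$ features. There are at most $(D+1)^k$ of them, which agrees with the second bound of Theorem~\ref{thm:learn}.

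The multilinear extension of $G$ maps $[-1,1]^k$ to $[-1,1]$, and is $1$-Lipschitz in each variable there. Substituting into it the approximations of $f_1,\ldots,f_k$ gives a vector in the new span, bounded by $1$, with expected average error at most $7\eps$. From now on, $D$ and $\mathcal P$ refer to the features of the class at hand, and $f$ is a member of the class with error $\OPT$.

\medskip\noindent{\bf Predicting one label.}
Let $r=\lceil CD\eps^{-2}\log(3/\eps)\rceil$, for a large constant $C$. Draw $N=2r$ examples $(x_i,y_i)$, and compute the features of $x_1,\ldots,x_N$. Independently, choose a uniformly random set $\mathcal I$ of $r$ indices, a uniformly random index $j\notin\mathcal I$, and a uniformly random $\zeta\in[-1,1]$. Find $P^*\in\mathcal P$ that maximizes $\sum_{i\in\mathcal I}y_iP_i$. This is a linear program with integer coefficients. Predict the label of $x_j$ to be $\sign(P_j^*-\zeta)$.

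The set $\mathcal P$ is the unit ball of a normed space of dimension at most $D$, so it has an $\eps$-net of size $(3/\eps)^D$ in the maximum norm. Hoeffding's inequality, which also holds for sampling without replacement~\cite{Hoe}, states that the mean of $r$ samples from a population in $[-1,1]$ deviates from the population mean by more than $\eps$ with probability at most $2e^{-r\eps^2/2}$. Apply it to each member of the net. With probability at least $1-\eps$, for all $P\in\mathcal P$ simultaneously, the averages of $y_iP_i$ over $\mathcal I$ and over its complement are both within $3\eps$ of the average over all indices. Together with Theorem~\ref{thm:feat}, this gives
\[
\EE[y_jP_j^*]\ge\EE[yf(x)]-O(\eps)=1-2\,\OPT-O(\eps).
\]
The prediction is wrong with probability $\EE(1-y_jP_j^*)/2\le\OPT+O(\eps)$.

\medskip\noindent{\bf The hypothesis.}
The prediction does not use $y_j$. Fix all the random choices and all the examples other than $(x_j,y_j)$. The prediction is then a function $h$ of $x_j$, which is evaluated by running the above procedure in time $(D/\eps)^{O(1)}$. We have shown that $\EE\,\err(h)\le\OPT+O(\eps)$. By Markov's inequality, $\err(h)\le\OPT+O(\eps)$ with probability $\Omega(\eps)$, for a larger implied constant in the error term.

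Generate $O(1/\eps)$ independent hypotheses in this way, and return the one that makes the fewest errors on $O(\eps^{-2}\log(3/\eps))$ fresh examples. By Hoeffding's inequality and a union bound, its error is at most $\OPT+O(\eps)$ with probability at least $9/10$. $\Box$

\end{document}
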